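\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\div{\operatorname{div}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}

\title[K-V vanishing for varieties of $\epsilon$-Fano type]{On Kawamata--Viehweg Vanishing for Varieties of $\epsilon$-Fano type over imperfect fields}
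\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kawamata--Viehweg vanishing for $n$-dimensional varieties of $\epsilon$-Fano type over any field whose characteristic is large in terms of $n$ and $\epsilon$. In particular, smooth Fano varieties of a given dimension satisfy Kodaira vanishing in large characteristic, which answers a question of Totaro. The proof also shows that these varieties are geometrically normal and form a bounded family.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In positive characteristic, Kodaira vanishing can fail even on smooth Fano varieties. Totaro \cite{To} gave examples in every characteristic $p$. Their dimension grows with $p$, and he asked whether Fano varieties of dimension $n$, smooth or singular, satisfy vanishing once $p$ is large in terms of $n$.

So far the answer was known in dimension at most three. For surfaces of del Pezzo type over perfect fields it is due to Cascini, Tanaka and Witaszek \cite{CTW}, and the optimal range $p>5$ to Arvidsson, Bernasconi and Lacini \cite{ABL}. Bhutani \cite{Bh} extended this to imperfect fields. Recently Jiang \cite{Ji} treated threefolds of Fano type over algebraically closed fields of large characteristic. These proofs use resolution of singularities and the minimal model program in characteristic $p$, which are not available in general.

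We treat every dimension and every field, given a lower bound on log discrepancies (see Definition \ref{D1}).

\begin{theorem}\label{T1}
For $n\geq1$ and $0<\epsilon\le1$ there is a number $p_0=p_0(n,\epsilon)$ with the following property. Let $X$ be an $n$-dimensional variety of $\epsilon$-Fano type over a field $k$ of characteristic $p>p_0$. Let $(X,\Delta)$ be a klt pair and $D$ a $\Q$-Cartier Weil divisor with $D-(K_X+\Delta)$ nef and big. Then
\[
H^i(X,\cO_X(D))=0\quad\text{for all } i>0 .
\]
\end{theorem}

No bound is imposed on $\Delta$, on the Cartier index of $D$, or on $[k:k^p]$. For smooth, regular or canonical Fano varieties we may take $\epsilon=1$, so that $p_0$ depends only on $n$. To our knowledge the theorem is new for $n=3$ over imperfect fields, and for $n\geq4$ even for smooth Fano varieties over algebraically closed fields.

The proof yields the Borisov--Alexeev--Borisov conjecture in large characteristic.

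\begin{corollary}\label{C1}
After increasing $p_0$, there is $c=c(n,\epsilon)$ such that every $X$ as in Theorem \ref{T1} with $H^0(X,\cO_X)=k$ has the following properties.
\begin{enumerate}
\item $X$ is geometrically normal and Cohen--Macaulay.
\item $X_{\bar k}$ is a subvariety of $\mathbb P^c$ of degree at most $c$.
\item If $X$ is regular, then $X$ is smooth.
\end{enumerate}
\end{corollary}

Boundedness in characteristic zero is Birkar's theorem \cite{Bi}, which we do not use. For threefolds over algebraically closed fields of large characteristic, see \cite{Ji} and the work of J.~Liu credited there. For surfaces over $F$-finite fields, see \cite{BTW}.

Imperfect fields arise from generic fibres, so we also get a statement about fibrations with total space of any dimension.

\begin{corollary}\label{C2}
Let $f\colon X\to Z$ be a projective contraction of relative dimension $n$ between normal varieties over an algebraically closed field of characteristic $p>p_0$. Suppose that $(X,\Delta)$ is $\epsilon$-lc and that $-(K_X+\Delta)$ is $f$-nef and $f$-big. Then a general fibre $X_z$ is normal and Cohen--Macaulay, and $H^i(X_z,\cO_{X_z})=0$ for $i>0$. If $X$ is smooth, so is $X_z$.
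\end{corollary}

\begin{remark}
One expects the bound in Theorem \ref{T1} to be independent of $\epsilon$, as it is in \cite{Bh} and \cite{Ji}. We do not prove this, and our $p_0$ is not explicit. The dependence on $n$ is necessary by \cite{To}. In Corollary \ref{C1}(3) the dependence on $\epsilon$ is also necessary, by \cite[Proposition 7.2]{BT}.
\end{remark}

\begin{proof}[Sketch of the proof of Theorem \ref{T1}]
We take a sequence of varieties with $p\to\infty$ and show that it is bounded. Vanishing then comes from a lifting to characteristic zero, as in \cite{CTW}.

Let $t$ be the first integer for which $|-tK_X|$ is generically unramified. Sections of high multiplicity at a generic point cut out the fibre of a rational fibration of $X$. This fibre is birationally bounded, and sections extend from it by the trace of Frobenius. These steps draw on the base loci of Ambro and Ito \cite{AI}, the covering families in Birkar's work, and the trace argument of Musta\c t\u a and Schwede \cite{MS}.

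The tools of characteristic zero now apply to the fibre. A self-improving estimate, modelled on proofs of semipositivity such as \cite{Pa}, bounds $t$. The valuation theory of \cite{JM} then gives a klt complement of bounded index on the fibre. It forces the base of the fibration to be a point, and it bounds $X$.
\end{proof}

\section{Preliminaries}

\subsection{Definitions}
A variety is an integral separated scheme of finite type over a field. Let $X$ be normal and $K_X+\Theta$ be $\mathbb R$-Cartier. For a prime divisor $E$ on any normal birational model, $\coeff_E\Theta$ is the coefficient of $E$ in the crepant transform of $\Theta$. We call $\Theta$ \emph{sub-klt} if all these coefficients are less than $1$. A \emph{pair} has an effective rational boundary. It is \emph{$\epsilon$-lc} if all these coefficients are at most $1-\epsilon$.

\begin{definition}\label{D1}
A normal projective variety $X$ is \emph{of $\epsilon$-Fano type} if there is an $\epsilon$-lc pair $(X,\Delta_0)$ with $-(K_X+\Delta_0)$ nef and big.
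\end{definition}

We work with sequences of objects over fields whose characteristics $p$ tend to infinity. We fix a nonprincipal ultrafilter and omit the index. Assertions are meant for almost all indices. A \emph{constant} is independent of the index, and limits, $O(\cdot)$ and $o(\cdot)$ refer to the ultrafilter.

The letter $q$ denotes a power of $p$ that is large for the given index. We write $a=o(q)$ if $\limsup_{q\to\infty}|a|/q=o(1)$, and similarly for $o(tq)$. In particular, anything independent of $q$ is $o(q)$.

\begin{definition}
Let $\kappa$ be a sequence of separably closed fields. Its ultraproduct is algebraically closed of characteristic zero. An object of finite type over the ultraproduct spreads out over a smooth $\mathbb Z$-algebra, and so defines a sequence of objects over $\kappa$. We call such a sequence \emph{bounded}, and the original object its \emph{limit}. A bounded $\mathbb R$-divisor is a combination of bounded prime divisors with constant coefficients.
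\end{definition}

Geometrically integral subvarieties of degree $O(1)$ in a fixed projective space are bounded. On a bounded smooth projective variety, effective divisors of degree $O(1)$ and numerically trivial line bundles are bounded. Constructible properties pass between a bounded sequence and its limit. So do the numerical relations among finitely many bounded divisors, by the Hodge index theorem. Resolutions and minimal model programs of bounded objects are always taken in the limit.

Let $X$ be a normal variety over an $F$-finite field, with function field $\K$. A generator $\omega$ of $\det\Omega_{\K}$ fixes the divisor $K_X$. It also fixes the map $T(f)=\Tr(f\omega)/\omega$, where $\Tr$ is the trace of the $q$-th power Frobenius. We have $T(g^qf)=gT(f)$ and, for every Weil divisor $D$,
\begin{equation}\label{trace}
T\bigl(H^0(X,qD+(1-q)K_X)\bigr)\subseteq H^0(X,D).
\end{equation}
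We also regard $T$ as a nonzero $\K$-linear map $\K^{1/q}\to\K$.

\begin{definition}
A \emph{polarized model} is a bounded smooth projective variety $W$ of dimension $d$, with a bounded rational top form and a bounded reduced very ample divisor $H$, such that the spaces $B_i=H^0(W,iH)$ satisfy $B_i=B_1^i$. We put $\|\sum c_EE\|=\sum|c_E|\,(H^{d-1}\cdot E)$.
\end{definition}

\subsection{Related Results}

\begin{theorem}[{\cite[Proposition 3.6, Corollary 3.8, \S4]{Ha}}]\label{hara}
Let $(W,\Sigma)$ be a bounded log smooth projective pair. Let $A$ be an ample $\Q$-divisor whose fractional part is supported on $\Sigma$.
\begin{enumerate}
\item $H^i(W,K_W+\lceil A\rceil)=0$ for $i>0$, whether or not $A$ is bounded.
\item If $A$ is bounded, then $\Tr\colon H^0(K_W+\lceil qA\rceil)\to H^0(K_W+\lceil A\rceil)$ is surjective after extending scalars to an algebraically closed field.
\end{enumerate}
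\end{theorem}

Let $\Theta$ be a bounded sub-klt $\Q$-divisor on a polarized model, with $-(K_W+\Theta)$ ample. Pass to a log resolution, add a small anti-ample exceptional divisor to $\Theta$, and apply (2). This gives a rational function $\psi$ with
\begin{equation}\label{split}
T(\psi)=1,\qquad \div\psi\geq(q-1)K_W+\lfloor q\Theta\rfloor .
\end{equation}

\begin{theorem}[{\cite{PW}, \cite[Theorem 1.1]{JW}}]\label{basechange}
Let $X$ be a normal projective variety with $H^0(X,\cO_X)=k$, and let $k'/k$ be purely inseparable. Let $\pi\colon X'\to X$ be induced by the normalization of $(X_{k'})_{\rm red}$. Then $\pi^*K_X-K_{X'}$ is linearly equivalent to an effective divisor.
\end{theorem}

In the next statement $A(v)$ is the log discrepancy of a real valuation $v$.

\begin{theorem}[{\cite[\S\S2, 6 and Theorem 7.3]{JM}}]\label{jm}
Let $\mathfrak b_\bullet$ be a graded sequence of ideals and $\mathfrak q\ne0$ an ideal on a smooth variety in characteristic zero. Then
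\[
\sup_m m\lct^{\mathfrak q}(\mathfrak b_m)=\inf_v\frac{A(v)+v(\mathfrak q)}{v(\mathfrak b_\bullet)},
\]
where $v$ runs over divisorial valuations or over all nontrivial real valuations. If this number is finite, some real valuation attains it.
\end{theorem}

We also use two results in characteristic zero from \cite{BCHM}. A $\Q$-factorial projective klt pair with big boundary and pseudo-effective log canonical divisor has a good minimal model. A $\Q$-factorial variety of Fano type has a finitely generated Cox ring.

\section{Lemmas and Propositions}

We begin with four independent lemmas.

\begin{lemma}\label{reduce}
In Theorem \ref{T1} and Corollary \ref{C1} we may assume that $k=H^0(X,\cO_X)$ is $F$-finite and separably closed.
\end{lemma}

\begin{proof}
Replace $k$ by $H^0(X,\cO_X)$ and descend all the data to a finitely generated subfield $k_0$. Normality, regularity, nefness and bigness descend. Suppose that a prime divisor on a normal model over $k_0$ has coefficient $a>0$. On the normalized base change to $k$, a divisor above it has coefficient at least $a$, because the conductor is effective. So the conditions klt and $\epsilon$-lc descend. Now pass to the separable closure of $k_0$. The conclusions are unchanged by field extension.
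\end{proof}

The next lemma is a form of the mechanism behind the factor $p-1$ in \cite{PW,JW}.

\begin{lemma}\label{insep}
Let $\K/\K'$ be a finitely generated inseparable extension, with $\K'$ algebraically closed in $\K$. Let $\Omega\supseteq\K'$ be algebraically closed, and let $\F$ be the fraction field of $(\K\otimes_{\K'}\Omega)_{\rm red}$. Let $U\subseteq\K$ be a $\K'$-subspace such that $U\otimes\Omega$ contains an element $s\neq0$ killed by the nilradical. Then $\Omega U\subseteq\F$ contains two elements with ratio $w^{p-1}$, for some $w\in\F\setminus\Omega$.
\end{lemma}

\begin{proof}
The nilradical is defined over a finite purely inseparable extension $\K''/\K'$. By linearity we may take $s\in U\otimes\K''$. Replace $\K'$ by a maximal intermediate field over which the base change of $\K$ is still a field with no new algebraic elements.

Choose $\sigma\in\K''\setminus\K'$ with $\sigma^p\in\K'$, and let $\partial=d/d\sigma$ on $\K(\sigma)$. The algebraic closure $\K'_1$ of $\K'$ in $\K(\sigma)$ is purely inseparable over $\K'$ and larger than $\K'(\sigma)$. If $\partial$ preserved it, it would have degree $p$ over $\K'_1\cap\K=\K'$. So there is $z\in\K'_1$ with $\partial z$ transcendental over $\K'$. Enlarge $\K''$ to contain $z$.

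Choose a $\K'$-linear form $\ell$ on $\K''$ with $(1\otimes\ell)(s)\ne0$. The $\K$-linear form $\lambda(a)=(1\otimes\ell)(sa)$ kills the nilradical, so it is defined on the field $\K\K''$. It maps $\K''$ into $U$. On $\K(\sigma)$ it equals $\partial^{p-1}(u\,\cdot)$ for some $u\neq0$. The Leibniz rule gives
\[
\sum_{b=0}^{p-1}\binom{p-1}{b}(-z)^{p-1-b}\lambda(z^b)=-u(\partial z)^{p-1}.
\]
Thus $u(\partial z)^{p-1}\in\Omega U$. The same identity with $\sigma$ in place of $z$ gives $u\in\Omega U$.
\end{proof}

We next show that \eqref{split} survives arbitrary perturbations of small degree. Compare the uniform bounds for $F$-signatures in \cite{AA,LP}. Scalars are extended to an algebraically closed field.

\begin{lemma}\label{stable}
Let $(W,H)$ be a polarized model and $\Theta$ a bounded $\mathbb R$-divisor with $K_W+\Theta\equiv0$. Let $\tau>0$ be a constant with $\Theta-\tau H$ sub-klt. If $\psi$ is a rational function with $\|\div\psi-q(K_W+\Theta)\|=o(q)$, then $1\in T(\psi B_{\lfloor\tau q\rfloor})$.
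\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_d\in B_1$ such that $(1:y_1:\dots:y_d)$ is a finite separable linear projection $W\to\mathbb P^d$. Write the given top form as $g\,dy_1\wedge\dots\wedge dy_d$. Let $\Sigma$ be a bounded reduced divisor containing $H$, the ramification divisor, and the supports of $\Theta$ and $K_W$. For a small constant $\gamma>0$ there is a bounded sub-klt $\Q$-divisor $\Theta_1\geq\Theta-\tau H+\gamma\Sigma$, supported on $\Sigma$, with $-(K_W+\Theta_1)$ ample. Let $\psi_1$ be given by \eqref{split} for $\Theta_1$.

Push the rounded-up positive part of $\div\psi-q(K_W+\Theta)$ forward to $\mathbb P^d$. Its equation is a polynomial $P(y)$ of degree $o(q)$ with
\[
\div P\geq\div\psi-q(K_W+\Theta)-o(q)H .
\]
Scale $P$ so that a monomial $y^\alpha$ of top degree has coefficient $1$. The Hasse derivative $\partial^{(\alpha)}$ is linear over $q$-th powers, and $\partial^{(\alpha)}P=1$. One checks on monomials that
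\[
\Tr(a\,\partial^{(\alpha)}b\;dy)=(-1)^{|\alpha|}\Tr(b\,\partial^{(\alpha)}a\;dy).
\]
Hence $h=P\,\partial^{(\alpha)}(g\psi_1)/(g\psi)$ satisfies $T(\psi h)=\pm1$.

The operator $\partial^{(\alpha)}$ preserves regularity outside $\Sigma$. Along a component of $\Sigma$ it lowers orders by at most $C|\alpha|$, with $C$ constant. Indeed, in local coordinates each derivative costs at most one. The increments of these coordinates are power series in those of $y$, and their pole orders grow linearly, at a rate bounded by the orders of the $y_i$ and of the Jacobian. Therefore $\div h\geq q(\Theta_1-\Theta)-o(q)\Sigma\geq-\tau qH$.
\end{proof}

The last of the four lemmas is a case of the conjecture of Jonsson and Musta\c t\u a. Xu \cite{Xu} proved its weak form for $\mathfrak q=\cO$, and the preprint \cite{ZV} proves it in general. We include a short argument for the case we need.

\begin{lemma}\label{qm}
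Let $N\geq0$ be a divisor and $v$ a nontrivial real valuation on the limit of a polarized model $W$. Suppose that for every $\delta>0$ there is a sub-klt $\Q$-divisor $\Theta\geq-N$ with $-(K_W+\Theta)$ ample and $A(v)-v(\Theta)<\delta$. Then $v$ is quasi-monomial.
\end{lemma}

\begin{proof}
Let $r$ be the transcendence degree of the graded ring of $v$. It is the sum of the rational rank and the residual transcendence degree, so it suffices to prove $r=d$ \cite[\S3.2]{JM}. Change $H$ so that it avoids the centre of $v$, and so that $B_1$ contains $f_1,\dots,f_r$ with algebraically independent initial forms.

Fix $\lambda\geq1$. Extend the $f_i$ to a basis $y_1,\dots,y_M$ of $B_\lambda$ with linearly independent initial forms. These forms generate a domain $G=S/I$ of dimension $r$, where $S$ is a polynomial ring with weights $\wt Y_a=v(y_a)$. Choose weighted homogeneous generators $P_b$ of $I$. Choose $e\geq1$ and $\delta_0>0$ with $\deg P_b\le e$ and $v(P_b(y))\geq\wt P_b+\delta_0$. Take $\Theta$ for $\delta=\delta_0/(2\lambda e)$.

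Let $w$ be the monomial retraction of $v$ on a log resolution of $\Theta$, the $y_a$ and the $P_b(y)$. It agrees with $v$ on these, and $A(w)\le A(v)$. Also $w\le v$ on each $B_i$. So the $w$-initial forms of the $y_a$ again generate $G$.

These finitely many data pass to characteristic $p$, and we extend scalars to an algebraically closed field. There $G$ is still a domain embedded in the graded ring of $w$, with separating transcendence basis $f_1,\dots,f_r$. Put $\phi(u)=T(\psi u)$, with $\psi$ as in \eqref{split}. The formula for the trace of a monomial gives
\[
\phi(1)=1,\qquad w(\phi(u))\geq w(u)/q-\delta,\qquad \phi(B_{iq})\subseteq H^0(N+iH).
\]
Let $\mu\le0$ be the minimum of $w(\phi(b(y)))-\wt(b)/q$ over weighted homogeneous $b\in S$. It is attained at a monomial with exponents less than $q$. Let $\Phi(b)$ be the class of $\phi(b(y))$ in degree $\mu+\wt(b)/q$, and extend additively. Then $\Phi\ne0$ and $\Phi(a^qb)=a\Phi(b)$.

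For $i=\lfloor q/(\lambda e)\rfloor$ we have $i\delta_0/q>\delta$, so $\Phi(I^i)=0$. Take a product $c$ of the $P_b$ with as many factors as possible such that $\Phi'=\Phi(c\,\cdot)\neq0$. Then $c(y)\in B_q$, and $\Phi'$ is defined on $G$.

The monomials $f^\alpha$ with $0\le\alpha_i<q$ are a basis of the fraction field of $G$ over its $q$-th powers. So $u\mapsto(\Phi'(uf^\alpha))_\alpha$ is injective. If $\deg u\le q/\lambda$, its entries are sums of initial forms of elements of $H^0(N+(r+2)H)$. Thus
\[
\dim G_{\le q/\lambda}\le h^0(N+(r+2)H)\,q^r .
\]
The variety $\Spec G\subseteq\mathbb A^M$ spans an affine space of dimension at least $M-1$, so its degree is at least $M-r$. Letting $q\to\infty$ gives $M-r\le r!\,h^0(N+(r+2)H)\lambda^r$. Since $M$ grows like $\lambda^d$, we get $r=d$.
\end{proof}

From now on $X$ is a sequence of $n$-dimensional varieties of $\epsilon$-Fano type, over fields as in Lemma \ref{reduce}, with $p\to\infty$. Let $\K$ be the function field. The divisor $L=-K_X$ is big. Put $R_m=H^0(X,mL)\subseteq\K$.

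For $0\le\nu\le\infty$ let $k_\nu=k^{1/p^\nu}$, and let $X_\nu$ be the normalization of $(X_{k_\nu})_{\rm red}$. Let $\K_\nu$ be its function field and $R_{\nu,m}=H^0(X_\nu,mL)$. For $\nu=\infty$ we write $\bar k$, $\bar\K$ and $\bar R_m$. By Theorem \ref{basechange} we may choose $K_{X_\nu}\le-L$. Apply \eqref{trace} with $D=K_{X_\nu}+(m+1)L$. Since $L$ is big, there is $m_0$, independent of $q$, such that
\begin{equation}\label{pad}
l\le q(m+1)-m_0\ \Longrightarrow\ T(\beta R_{\nu,l})\subseteq R_{\nu,m}\ \text{ for some }\beta\in\K_\nu^\times .
\end{equation}

Let $t\geq1$ be the least integer such that no nonzero $k$-derivation of $\K$ kills all ratios of elements of $R_t$. Choose $\sigma_0,\dots,\sigma_n\in R_t$ such that the $x_i=\sigma_i/\sigma_0$ form a separating transcendence basis of $\bar\K/\bar k$. Exponents in monomials $x^\alpha$ will satisfy $0\le\alpha_i<q$.

Let $\Omega$ be algebraically closed of infinite transcendence degree over $\bar k$. The scheme $Y=\Spec(\bar\K\otimes_{\bar k}\Omega)$ is regular, and the $x^\alpha$ are a basis of each of its local rings over the $q$-th powers. A \emph{point} of $Y$ means a $\bar k$-embedding $x\colon\bar\K\to\Omega$. Let $Z(\mu,x)\subseteq Y$ be the subscheme defined by all $f\in\bar R_m\otimes\Omega$, $m\geq1$, with $\mult_xf>\mu m$. It is defined over $x(\bar\K)$.

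An integral closed subscheme $F\subseteq Y$ \emph{has slope $\mu$} if, for some $m$, elements of $\bar R_m\otimes\Omega$ generate an $\m$-primary ideal $\mathfrak a\subseteq\m^{\lceil\mu m\rceil}$ in $(\cO_{Y,F},\m)$. The scheme $Y$ itself has every slope.

\begin{lemma}\label{socle}
Let $F$ have slope $\mu$, and let $O$ be the local ring of $\K_\nu\otimes_{k_\nu}\Omega$ at $F$. Let $J\subsetneq O$ be an ideal whose image in $O_{\rm red}=\cO_{Y,F}$ contains $\m^a$.
\begin{enumerate}
\item For some $l\le(a+n)q/\mu+o(q)$, the image of $R_{\nu,l}^{1/q}\otimes_{k_\nu}\Omega$ in $P=\K_\nu^{1/q}\otimes_{\K_\nu}O/J$ contains a nonzero socle element $g$.
\item If $m+1>(a+n)/\mu+nt$, the image of $R_{\nu,m}\otimes\Omega$ in $O/J$ contains a nonzero socle element. If $F$ is a point, the term $nt$ may be omitted.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $P$ is local Artinian. The $q$-th power map identifies its quotient by the nilradical of $k_\nu^{1/q}\otimes_{k_\nu}\Omega$ with $O/J^{[q]}$. It maps $R_{\nu,l}^{1/q}\otimes\Omega$ onto $R_{\nu,l}\otimes\Omega$. After taking $p$-th powers, we may assume that the generators of $\mathfrak a$ come from some $R_{\nu,m'}\otimes\Omega$.

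Start with $g=1$. For each of the following sets in turn, multiply $g$ by its elements, or by their lifts, for as long as the product stays nonzero:
\begin{itemize}
\item the nilradical of $k_\nu^{1/q}\otimes\Omega$;
\item fixed homogeneous generators of the nilradical of $O$;
\item the generators of $\mathfrak a$;
\item fixed homogeneous generators of $\m$.
\end{itemize}
The result lies in the socle. The first stage costs no degree. The second and fourth cost a degree bounded independently of $q$. The third costs at most $(a+n)q/\mu$, because $\m^{(a+n)q}\subseteq(\m^a)^{[q]}$. This proves (1), with an error term independent of $q$.

The map $T$ gives a perfect pairing $P\times P\to O/J$. The residue field of $P$ is spanned over $O$ by the $q$-th roots of the $\beta\sigma_0^{nq}x^\alpha$, for any unit $\beta$. So $g$ pairs nontrivially with one of them, and the value lies in the socle of $O/J$. Now use \eqref{pad}. If $F$ is a point, $\beta^{1/q}$ alone spans the residue field.
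\end{proof}

\begin{lemma}\label{compare}
If $x\in F\subseteq Z(C/t,x)$, then every nonzero $f\in\bar R_m\otimes\Omega$ satisfies
\[
\mult_Ff\geq\frac{\mult_xf-Cm/t}{(n+1)(C+1)} .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is positive, so that $a=\mult_Ff\geq1$. For $b=\lfloor(q-1)/a\rfloor$ we have $f^b\notin\m^{[q]}$. Hence some $f'=T(\beta\sigma_0^{nq}x^\alpha f^b)$ does not vanish on $F$. By \eqref{pad} we may take $f'\in\bar R_{m'}\otimes\Omega$ with $m'=\lceil m/a\rceil+nt$. Since $T(\m_x^{(i+n)q})\subseteq\m_x^i$, we obtain
\[
\frac{\mult_xf}{a}-n-1\le\mult_xf'\le\frac{Cm'}t\le\frac{Cm}{at}+C(n+1).\qedhere
\]
\end{proof}

For $F\subseteq Y$ with function field $\F$ and a Weil divisor $D$ on $X$, let $V(D)\subseteq\F$ be the $\Omega$-span of $H^0(X,D)$. Put $V_m=V(mL)$. A subspace of $\F$ is \emph{birational} if its ratios generate $\F$.

\begin{proposition}\label{fibre}
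There is a field $k\subseteq\K'\subseteq\K$, with $\K/\K'$ regular of transcendence degree $d\geq1$, whose geometric generic fibre $F=\Spec(\K\otimes_{\K'}\Omega)\subseteq Y$ has the following properties.
\begin{enumerate}
\item $F$ has a slope $\mu$ with $\mu t\to\infty$.
\item $V_m$ is birational for $m\geq(d+3)t$, and $\dim V_m=O(1)$ for $m=O(t)$.
\item Let $m_1=O(t)$, and let $U\subseteq V_{m_1}$ be birational, with moving part $H$ on a normal projective model where it is free. Then $H^d=O(1)$. There is a constant $C$ such that, for all $m$ and all nonzero $s,s'\in V_m$,
\[
H^{d-1}\cdot\div_\infty(s/s')\le Cm/t .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the subscheme $F$.} The scheme $Z((n+3)/t,x)$ has positive dimension at $x$. Otherwise $x$ has slope $(n+3)/t$. Apply Lemma \ref{socle}(2) with $\nu=0$ to the ideals of colength at most $2$. It shows that $R_{t-1}$ separates all tangent vectors of $X_\Omega$ at $x$. This contradicts the choice of $t$, or the equality $R_0=k$.

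Call $F$ \emph{thin at $x$} if $x\in F\subseteq Z(C/t,x)$ for a constant $C$. Choose a thin $F$ of the largest possible dimension $d\geq1$. It is a component of $Z(S/t,x)$ for every large constant $S$, and hence for some sequence $S\to\infty$. Lemma \ref{compare} gives (1).

\emph{Step 2: degrees on $F$.} Thinness gives $\dim V_m=O(1)$ for $m=O(t)$. Take $g$ from Lemma \ref{socle}(1), with $\nu=0$ and $J$ maximal. Then $l=o(tq)$. For $m\geq(d+2)t$, the formula $\phi(h)=T(g(\beta h)^{1/q})$ defines a nonzero $q^{-1}$-linear map $\F\to\F$ with $\phi(V_{(d+1)tq})\subseteq V_m$.

Renumber so that $x_1,\dots,x_d$ is a separating basis of $\F$, and use monomials in these. The map $u\mapsto(\phi(u\sigma_0^{dq}x^\alpha))_\alpha$ embeds $V_{tq}$ in $V_m^{\oplus q^d}$. Therefore
\begin{equation}\label{vol}
\dim V_{tq}\le O(1)\,q^d .
\end{equation}
Since $L$ is big, $V_{tq}$ spans $\F$ over $\Omega(x_1,\dots,x_d)$. So the elements $u\sigma_0^{dq}x^\alpha$ span $\F$ over the $q$-th powers of that field. Applying $\phi$, we see that $V_m$ spans $\F$ over $\Omega(x_1,\dots,x_d)$. Hence $V_mV_t$ is birational, which proves (2).

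For (3), let $M$ be the moving part of the pencil $\langle s,s'\rangle$ on a model where it is free. The powers of the birational space $\langle s,s'\rangle^{m_1}U^m\subseteq V_{2mm_1}$ are controlled by \eqref{vol}. Thus
\[
m^dH^d+m_1m^{d-1}(H^{d-1}\cdot M)\le(m_1M+mH)^d\le O(1)(mm_1/t)^d ,
\]
which gives (3). By taking $p$-th powers, (3) also holds for restrictions of elements of $\bar R_m\otimes\Omega$.

\emph{Step 3: $F$ is a fibre.} Let $\bar\K'\supseteq\bar k$ be the field of definition of $F$. Replace $x$ by a point of $F$ that is generic over $\bar\K'$. The map defined by a birational $V_{m_1}$ is an immersion at $x$, and the multiplicity of a divisor is at most its degree. So by (3), $F$ is thin at the new point. It is a component of $Z=Z(C/t,x)$ for a constant $C$.

Let $F'$ be a conjugate of $F$ over $x(\bar\K)$. Let $G$ be the closure of $\bigcup\theta F'$, where $\theta$ runs over the automorphisms of $\Omega$ fixing the algebraic closure of $\bar\K'$. Then $G$ is irreducible. It contains $F'$, and it contains $F$ because the points $\theta x$ are dense in $F$. Let $S$ be a large constant and $\mult_xf>Sm/t$. Lemma \ref{compare} gives $\mult_{\theta x}f\geq\mult_Ff>Cm/t$, so $f$ vanishes on $\theta F'$. Hence $G$ is thin at $x$, and $F=G=F'$.

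Put $m=(n+1)t$. The image of $\bar R_m\otimes\Omega$ in $\cO_{Z,F}$ has dimension less than some constant $a$. Suppose that $\cO_{Z,F}$ has a quotient of length $a$. Apply Lemma \ref{socle}(2) to it with $\nu=\infty$, divide by the socle element found, and repeat. This gives $a$ independent elements of the image, a contradiction. So $\cO_{Z,F}$ has length less than $p$.

Geometric multiplicities are powers of $p$. The component of $Z$ over $x(\bar\K)$ lying below $F$ is therefore geometrically integral, and $\bar\K'\subseteq x(\bar\K)$. As $x$ is generic, $x(\bar\K)$ is the function field of $F$ over $\bar\K'$. Identify $\bar\K$ with $x(\bar\K)$. Then $\bar\K/\bar\K'$ is regular, with geometric generic fibre $F$.

\emph{Step 4: descent to $k$.} The field $\K'_\nu=\K_\nu\cap\bar\K'$ is algebraically closed in $\K_\nu$, and $\K_\nu/\K'_\nu$ is separable for large $\nu$. Suppose that it is inseparable for some $\nu$, and take the largest one. Then $\bar\K$ is regular over $\K'_{\nu+1}\bar k$, so this field equals $\bar\K'$. It follows that $(\bar\K')^p\subseteq\K'_\nu\bar k$.

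Let $J$ be the ideal defining $\K_\nu\otimes_{\K'_\nu}\Omega$. Its image in $\cO_{Y,F}$ contains $\m^{[p]}\supseteq\m^{np}$. By Lemma \ref{socle}(2), the space $\K'_\nu R_{\nu,m}$ satisfies the hypothesis of Lemma \ref{insep} for some $m=o(pt)$. That lemma and (3) give $p-1\le Cm/t=o(p)$, which is absurd. So we may take $\K'=\K'_0$.
\end{proof}

Choose the form $\omega$ defining $K_X$ to be the product of $dx_1\wedge\dots\wedge dx_d$ and a generator of $\det\Omega_{\K'}$. The first factor defines $T$ on $\F$.

\begin{lemma}\label{extend}
In each statement below there are $l=o(tq)$ and $0\ne u\in V_l$ such that the statement holds for all Weil divisors $D$ on $X$. We write $V'(D)=T\bigl(u\,V(qD+(q-1-l)L)\bigr)$.
\begin{enumerate}
\item $V'(D)\subseteq V(D)$.
\item Fix a nonzero $k$-derivation $\partial$ of $\K'$. If $V'(D)\neq0$, then $H^0(X,D)$ is not contained in $s\cdot\ker\partial$ for any $s\in\K^\times$.
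\end{enumerate}
We may require $l$ to be divisible by any given integer independent of $q$.
\end{lemma}

\begin{proof}
For (1) let $\Lambda=\Omega$. For (2) let $\Lambda=\Omega[\eta]/(\eta^2)$, made a $\K'$-algebra by $z\mapsto z+\eta\,\partial z$. Apply Lemma \ref{socle}(1), with $O/J$ the local ring of $\K\otimes_{\K'}\Lambda$ at $F$.

The ring $A=\K'^{1/q}\otimes_{\K'}\Lambda$ is local Gorenstein. Let $\xi$ generate its socle. The element $g$ lies in the free $A$-module $(\K'R_l)^{1/q}\otimes_{\K'^{1/q}}A$ and is killed by the maximal ideal of $A$. So $g=u^{1/q}\xi$ with $0\neq u\in V_l$.

The trace of $\K$ is the relative trace followed by the trace $T'$ of $\K'$, and $T'(\xi)$ generates the socle of $\Lambda$. Let $h\in H^0(X,qD+(q-1-l)L)$. By \eqref{trace}, the element
\[
T(gh^{1/q})=T(uh)\,T'(\xi)
\]
lies in the image of $H^0(X,D)\otimes\Omega$ in $O/J$. This proves (1). It also proves (2), since the image of $(s\ker\partial)\otimes\Omega$ is $\Omega s$, which has no nonzero nilpotent element. To adjust $l$, multiply $u$ by a section of suitable degree.
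\end{proof}

Let $\kappa\subseteq\Omega$ be the separable closure of $\K'$. By Proposition \ref{fibre}, the field $\K\otimes_{\K'}\kappa$ has polarized models $(W,H)$, with $K_W=\div(dx_1\wedge\dots\wedge dx_d)$. Bounded functions are quotients of forms of bounded degree in $V_{(d+3)t}$. So for each polarized model there are $m_1$ and $s_1$ with
\begin{equation}\label{s1}
t\le m_1=O(t),\qquad 0\neq s_1B_1\subseteq V_{m_1}.
\end{equation}
For $0\ne s\in V_m$ put $\Theta_s=\frac1m\div s-K_W$. Proposition \ref{fibre}(3), applied to powers, gives a constant $C$ such that
\begin{equation}\label{close}
\|\Theta_s-\Theta_{s'}\|\le C/t\qquad\text{for all $s,s'$ of any positive degrees.}
\end{equation}
The spaces $V_m$ are defined over $\kappa$, and we choose sections over $\kappa$, except for the $u$ of Lemma \ref{extend}. Given $s$, every $V_i$ with $i$ large contains an element $s^a\beta\ne0$, with $\beta$ in a finite set independent of $i$. We use this to fill up degrees.

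A prime divisor $E$ over $W$ induces a divisorial valuation of $\K$. We say that $E$ \emph{lies on $X$} if this is the valuation of a prime divisor of $X$. For $s\in R_m$, the boundaries $\Theta_s$ on $W$ and $\frac1m\div s+L$ on $X$ have the same coefficient at $E$, namely $\frac1m\ord_Es-\ord_E\omega$. A nef and big class has effective representatives with arbitrarily small order along finitely many divisors. Hence:
\begin{itemize}
\item[(a)] for any finitely many $E$, some $s$ has $\coeff_E\Theta_s\le1-\epsilon/2$ for all of them;
\item[(b)] if $E$ lies on $X$, then $\coeff_E\Theta_s\geq0$ for all $s$.
\end{itemize}

\begin{lemma}\label{support}
Let $0\neq s\in V_m$ with $m=O(t)$. Then $\Theta_s$ has bounded support and $\|\Theta_s\|=O(1)$. So its coefficients converge, and their limits define a bounded divisor $\Theta_s^\infty\equiv-K_W$. If $\Theta_s^\infty$ is sub-klt, some polarized model contains every divisor over $W$ that lies on $X$.
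\end{lemma}

\begin{proof}
Write $\Theta_s=\sum\theta_EE$. For $(d+3)t\le i<(d+3)t+m$ choose $0\ne s'\in V_i$. As $i\Theta_{s'}$ is integral, \eqref{close} gives
\[
\sum\operatorname{dist}(i\theta_E,\mathbb Z)\,\|E\|=O(1).
\]
If $\theta_E\notin\mathbb Z$, the average of $\operatorname{dist}(i\theta_E,\mathbb Z)$ over these $i$ is at least $1/5$. So such $E$ have total degree $O(1)$. By (a) and \eqref{close}, $\sum_{\theta_E\geq1}\theta_E\|E\|\le2C/\epsilon$. Thus the positive part of $\Theta_s$ has degree $O(1)$. So does the negative part, since $\Theta_s\equiv-K_W$. This also bounds the components with integer coefficient.

Suppose that $\Theta_s^\infty$ is sub-klt. On a log resolution, $\Theta_s\le(1-c)\Sigma$ for a reduced simple normal crossing divisor $\Sigma$ and a rational constant $c>0$. On a further resolution, the components of positive coefficient in the crepant transform of $(1-c)\Sigma$ are smooth and disjoint \cite[Proposition 2.36]{KM}. In any characteristic, every divisor exceptional over that model has negative coefficient. By (b), it does not lie on $X$.
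\end{proof}

\begin{proposition}\label{tbounded}
We have $t=O(1)$.
\end{proposition}

\begin{proof}
Suppose that $t\to\infty$. By \eqref{close}, $\Theta=\Theta_s^\infty$ does not depend on $s$. By (a), applied on a log resolution, it is sub-klt. Choose $W$ containing all divisors that lie on $X$, and choose $s_1$ as in \eqref{s1}. Replace $s_1$ by $s_1^2b$, with $b\in B_1$ general. Then $\Theta_{s_1}$ has an ample component with positive coefficient.

\emph{Step 1: a big divisor.} Let $\Sigma$ be the sum of those components of $\Theta_{s_1}$ that do not lie on $X$ or have positive coefficient in $\Theta$. By (b), the numerically trivial divisor $\Theta_{s_1}-\Theta$ is effective outside $\Sigma$. The ample component is in $\Sigma$ or in this effective part. So $\Sigma$ is big, also in the limit. Choose a bounded function $y\neq0$ and a constant $r$ with $yB_1\subseteq H^0(W,r\Sigma)$. Fix a basis of $B_1$ and a constant $0<\gamma<1/3$ such that
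\begin{equation}\label{gamma}
\Theta-\gamma\div y-3\gamma\div f\ \text{ is sub-klt for each $f$ in the basis.}
\end{equation}
Fix a constant $\delta>0$ with $C\delta(1+3/\gamma)<1$, where $C$ is as in \eqref{close}.

\emph{Step 2: functions on the base.} Work on a log resolution of $\Theta_{s_1}+H$, with crepant boundaries and canonical divisor $K$. Let $\eta>0$ be a small constant. By Dirichlet's theorem there are a constant $Q$ and an integer $m=i\lfloor\delta t/Q\rfloor$, with $1\le i\le Q$, such that $m\Theta_{s_1}$ is coefficientwise within $\eta$ of an integral divisor $G_0$.

The integral divisor $M=G_0+mK$ is numerically equivalent to $G_0-m\Theta_{s_1}$. So $M\equiv0$ if $\eta$ is small, and $\cO(M)$ is bounded. The limit $\Theta'$ of $(m+1)\Theta_{s_1}-G_0$ has coefficients less than $1$, and $K+\Theta'\equiv0$.

Fix a constant $0<\tau<\lim m/m_1$. Choose a bounded $\Q$-divisor $\Theta_1\geq\Theta'-\tau H$ with simple normal crossings, coefficients less than $1$, and $-(K+\Theta_1)$ ample. Kawamata--Viehweg vanishing in the limit gives
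\[
h^0(-\lfloor\Theta_1\rfloor-M)=\chi(-\lfloor\Theta_1\rfloor-M)=\chi(-\lfloor\Theta_1\rfloor)=h^0(-\lfloor\Theta_1\rfloor)>0 .
\]
So there is a function $u_0$ such that $\div u_0-M$ is bounded and at least $\lfloor\Theta_1\rfloor$. Put $\Theta''=\Theta'-(\div u_0-M)$. Then $\Theta''-\tau H\le\{\Theta_1\}$ is sub-klt.

Take $u$ and $l$ from either part of Lemma \ref{extend}, and take $s_1^a\beta\in V_{q(m+1)-1-l}$. Then $a\geq\tau q$. By \eqref{close}, $\div u=l(K+\Theta_{s_1})+o(q)$. Hence $\psi=us_1^a\beta/u_0^q$ has divisor $q(K+\Theta'')+o(q)$. Lemma \ref{stable} on $W$ and \eqref{s1} give $u_0\in V'(mL)$.

By Lemma \ref{extend}(1), $V_m\neq0$. Since $Cm/t<1$, \eqref{close} shows that $\dim V_m=1$. So $R_m=s_0U$ with $1\in U\subseteq\K'$. By Lemma \ref{extend}(2), no nonzero $k$-derivation of $\K'$ kills $U$. Thus $\K'$ is algebraic over $k(U)$.

\emph{Step 3: the contradiction.} Put $\Gamma=\div s_0+mL\geq0$ on $X$, so that $U\subseteq H^0(X,\Gamma)$. Let $G$ be $r$ times the sum of the prime divisors of $X$ that come from components of $\Sigma$. Their coefficients in $\Gamma$ tend to infinity, so $G\le\Gamma$. Define
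\[
\rho=\inf\{\,b/i:\ i\geq1,\ b\geq0,\ y^iB_i\subseteq V(iG+b\Gamma)\,\}.
\]

We check that $\rho<\infty$. Call a prime divisor of $X$ horizontal if its valuation is trivial on $\K'$. By Galois descent and the choice of $W$, the space $yB_1$ lies in the span of elements of $\K$ whose horizontal poles are bounded by $G$. The valuation of any other prime divisor of $X$ is nontrivial on $k(U)$. So some nonzero element of $U^b\subseteq H^0(X,b\Gamma)$ vanishes on it as a section. Such elements are constant on $F$, and multiplying by them removes the remaining poles.

Let $(i,b)$ occur in the definition of $\rho$. Put $b'=\lceil(1-\gamma)b/i\rceil+1$ and $D=G+b'\Gamma$. Take $u$ and $l$ from Lemma \ref{extend}(1), with $m\mid l$, so that $l/m=o(q)$. Take $0\neq s\in V_{q-1}$, a multiple $j=(1-\gamma)q+o(q)$ of $i$, and $j'=\lfloor3\gamma q\rfloor$. Then
\[
s_0^{-l/m}s\,y^jB_j\subseteq V(qD+(q-1-l)L).
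\]
For $f$ in the basis put $\psi=us_0^{-l/m}s\,y^{j-q}f^{-j'}$. By \eqref{close},
\[
\div\psi=q(K_W+\Theta-\gamma\div y-3\gamma\div f)+o(q).
\]
By \eqref{gamma} and Lemma \ref{stable}, $T(\psi h)=1$ for some $h\in B_{\lfloor\gamma q\rfloor}$. Since $f^{q-j'}h\in B_j$, we get
\[
yf=T\bigl(us_0^{-l/m}s\,y^jf^{q-j'}h\bigr)\in V(D).
\]
Thus $\rho\le b'\le(1-\gamma)b/i+2$, and therefore $\rho\le2/\gamma$.

Now choose $(i,b)$ with $b\le3i/\gamma$, and a nonconstant $f\in B_1$. As $G\le\Gamma$, the function $f^i$ is a ratio of elements of $V_{(i+b)m}$. So \eqref{close} gives
\[
i\le\|\div f^i\|\le C(i+b)m/t\le C\delta(1+3/\gamma)\,i<i .\qedhere
\]
\end{proof}

\begin{proposition}\label{klt}
There are a constant $m$ and $s\in V_m$ with $\Theta_s$ sub-klt. Moreover $\K'=k$.
\end{proposition}

\begin{proof}
By Proposition \ref{tbounded} and Lemma \ref{support}, $m_1$ is constant and $V_m$ is bounded for each constant $m$. Take $y_1,\dots,y_d$ and $g$ as in the proof of Lemma \ref{stable}. Every $\psi\in\F$ satisfies
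\[
g\psi=\sum_\alpha(y_1\cdots y_d)^{q-1}y^{-\alpha}\,\bigl(g\,T(y^\alpha\psi)\bigr)^q .
\]
So $\min_\alpha\ord_ET(y^\alpha\psi)\le\ord_E(\psi)/q+c_E$, where $c_E=|\ord_Eg|+\sum|\ord_Ey_b|$.

Let $E$ be a bounded prime divisor over $W$ and $i\geq0$ a constant. Let $0\neq s\in V_m$, with $m$ arbitrary. Take $u$ and $l$ from Lemma \ref{extend}(1), and $\psi=us^a\beta$ with $s^a\beta\in V_{q(i+1)-1-l}$. Then $s_1^dT(y^\alpha\psi)\in V_{i+dm_1}$. By \eqref{close} on a model containing $E$, we have $\ord_Eu=o(q)$ and $\ord_E(s)/m=O(1)$. Therefore
\begin{equation}\label{approx}
\min_{s'\in V_{i+dm_1}}\ord_Es'\le(i+1)\frac{\ord_Es}{m}+c_E+d\ord_Es_1+o(1).
\end{equation}

First take $i=0$ and $m$ constant. Outside the divisors of $g$, $s_1$ and the $y_b$, every pole of $s$ is then a pole of an element of $V_{dm_1}$. Together with \eqref{close}, this gives one bounded divisor $N\geq0$ with $\Theta_s\geq-N$ for all $s$ of constant degree. We may assume that $N-K_W$ is ample.

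In the limit, the divisors $m(\Theta_s+N)$ form a graded linear series. Let $\mathfrak b_\bullet$ be its base ideals. Put $\mathfrak q=\cO(-N)$ and
\[
a(v)=A(v)+v(N)-v(\mathfrak b_\bullet).
\]
Apply \eqref{approx} to a section given by (a), and let $i\to\infty$. We obtain
\begin{equation}\label{gap}
a(\ord_E)\geq\epsilon/2\quad\text{for every prime divisor $E$ over the limit of $W$.}
\end{equation}
So the number in Theorem \ref{jm} is at least $1$.

Suppose that it equals $1$. Then $a(v)=0$ for some nontrivial $v$. Let $\delta>0$ be small and rational, and let $s$ be general of sufficiently divisible degree. The divisor $\Theta=(1-\delta)(\Theta_s+N)-N$ is sub-klt. Moreover $-(K_W+\Theta)$ is ample, and $A(v)-v(\Theta)\le\delta v(\mathfrak b_\bullet)$. By Lemma \ref{qm}, $v=v_\alpha$ is monomial with positive weights $\alpha$ on a log resolution of $N$.

The function $\alpha\mapsto a(v_\alpha)$ is convex and homogeneous, hence Lipschitz on a cone around $\alpha$. By Dirichlet's theorem there are positive integral vectors $\alpha'$ arbitrarily close to the ray through $\alpha$. Then $a(v_{\alpha'})<\epsilon/2$, and $v_{\alpha'}$ is a positive integral multiple of some $\ord_E$. This contradicts \eqref{gap}.

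The number is thus greater than $1$, so $\Theta_s$ is sub-klt for a general $s$ of some constant degree $m$. Replacing $s$ by $s^is_1$ with $i$ large, we may assume that $sB_1\subseteq V_m$.

Finally, suppose that $\K'$ has a nonzero $k$-derivation. Take $u$ and $l$ from Lemma \ref{extend}(2), and $s^a\beta\in V_{q-1-l}$. Lemma \ref{stable}, with $\psi=us^a\beta$ and $\tau=1/(2m)$, gives $V'(0)\neq0$. This is impossible, as $H^0(X,\cO_X)=k$. So $\K'$ is separable algebraic over $k$, and $\K'=k$.
\end{proof}

\section{Main Theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that there is a sequence of counterexamples with $p\to\infty$, over fields as in Lemma \ref{reduce}. By Proposition \ref{klt}, $X$ is birational over $k$ to a polarized model $W$ carrying a bounded sub-klt divisor $\Theta_s$.

\emph{Step 1: a bounded model of Fano type.} By Lemma \ref{support}, we may assume that $\Theta_s$ has simple normal crossings and that $W$ contains all prime divisors of $X$. Replace $s$ by $s^is_1b$, with $i$ a large constant and $b\in B_1$ general. Write $\Theta_s=\Theta^+-\Theta^-$ for the positive and negative parts. Then $(W,\Theta^+)$ is klt and $\Theta^+$ is big.

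By (b), $\Theta^-$ is exceptional over $X$. So $K_W+\Theta^+\sim_\Q\Theta^-$ has Kodaira dimension zero, also in the limit. A good minimal model $W\dashrightarrow W'$ contracts exactly $\Theta^-$. The limit of $W'$ is $\Q$-factorial and has a big klt Calabi--Yau boundary, so it is of Fano type. The variety $W'$ still contains all prime divisors of $X$.

\emph{Step 2: the Cox ring.} We have $H^1(\cO_W)=H^2(\cO_W)=0$, since this holds in the limit. So line bundles on $W$ lift to characteristic zero in the spread-out family, and generators of the Picard group of the limit generate that of $W$.

The Cox ring of the limit of $W'$ is finitely generated and normal. Its spectrum contains the torsor over the smooth locus of $W'$, with complement of codimension at least two. These properties spread out, so the same sections generate the Cox ring of $W'$.

Hence there is a bounded reduced divisor $\Sigma'$ on $W'$ with the following properties. Its components generate the class group. Its complement $U$ is smooth and affine. For every divisor $G$ supported on $\Sigma'$, the space $H^0(W',G)$ is spanned by units of $U$.

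A prime divisor of $W'$ that is exceptional over $X$ does not move, so it lies in $\Sigma'$. Let $\Sigma_X$ be the transform of $\Sigma'$. Allowing large poles along the exceptional divisors, we see that $H^0(X,G)$ is spanned by units of $U$ whenever $G$ is supported on $\Sigma_X$.

\emph{Step 3: a bounded resolution of $X$.} Let $\mathsf M=(\cO(U)^\times/k^\times)\otimes\Q$. For a $\Q$-divisor $G$ supported on $\Sigma_X$, consider the polytope
\[
\Pi_G=\{f\in\mathsf M:\ \div_Xf+G\geq0\}.
\]
Its defining linear forms belong to a fixed finite set. So only finitely many normal fans occur, and we fix a common refinement of them.

Choose a bounded log smooth compactification $(W,\Sigma)$ of $U$ that dominates $W'$. After a toroidal modification, the forms $\ord_E$ of the components $E$ through any given point lie in one cone of the fixed fan. Then, for each nonempty $\Pi=\Pi_G$, the divisor
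\[
P_\Pi=\sum_{E\subseteq\Sigma}\Bigl(-\min_{f\in\Pi}\ord_Ef\Bigr)E
\]
is semiample. Indeed, at each point one vertex of $\Pi$ attains all the relevant minima. Divisible multiples of $P_\Pi$ are the moving parts of the corresponding multiples of $G$. Taking $G$ ample, we see that $\pi\colon W\to X$ is a morphism.

\emph{Step 4: vanishing.} Move $D$ and $K_W$ in their classes so that they are supported on $\Sigma_X$ and $\Sigma$, and put $K_X=\pi_*K_W$. Let $\Pi=\Pi_{D-K_X}$ and $P=P_\Pi$.

Choose an effective $A\sim_\Q D-(K_X+\Delta)$ with small order along the components of $\Sigma$. Write $K_X+\Delta+A=D+\frac1m\div f$. As $f$ is a sum of units in $m\Pi$, we have $P\geq-\frac1m\div f$ along $\Sigma$. Let $\Delta_W$ be the crepant transform of $\Delta+A$. Its coefficients along $\Sigma$ are less than $1$, and $K_W+P\geq\pi^*D-\Delta_W$ along $\Sigma$. Thus $K_W+\lceil P\rceil\geq\lfloor\pi^*D\rfloor$. Also $\pi_*P\le D-K_X$, by the definition of $\Pi$. Therefore
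\[
\pi_*\cO_W(K_W+\lceil P\rceil)=\cO_X(D).
\]

Since $D-K_X$ is big, $\Pi$ has an interior point $f_0$. No $\ord_E$ with $E\subseteq\Sigma$ vanishes on $\mathsf M$, because $U$ is affine and $\cO(U)$ is spanned by units. So $P+\div f_0$ has positive coefficients along all of $\Sigma$. Let $H'$ be an ample divisor supported on $\Sigma$. For rational $0<\eta'\ll\eta\ll1$, the divisor
\[
P-\eta(P+\div f_0)+\eta'H'
\]
is ample and has the same round-up as $P$. Theorem \ref{hara}(1) now gives
\[
H^i(W,K_W+\lceil P\rceil+j\pi^*A_0)=0\qquad(i>0,\ j\geq0)
\]
for an ample Cartier divisor $A_0$ on $X$. Taking $j\gg0$, we find that the higher direct images of $\cO_W(K_W+\lceil P\rceil)$ vanish. Taking $j=0$, we get $H^i(X,\cO_X(D))=0$ for $i>0$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Otherwise there is a sequence of counterexamples with $p\to\infty$ and $c\to\infty$. Steps 1--3 above apply to it. The variety $X$ is the contraction of $W$ defined by some $P_\Pi$. If two polytopes have the same normal fan, each is a Minkowski summand of a multiple of the other, so they define the same contraction. We may thus take $\Pi$ constant, and $X$ is bounded over $k$.

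The limit of $X$ is normal. It is a birational contraction of the limit of $W'$, so it has a klt Calabi--Yau boundary and is Cohen--Macaulay. This gives (1) and (2) along the sequence. A singular point of the limit gives a $k$-rational point where $X$ is not smooth, and such a point is not regular. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The generic fibre is of $\epsilon$-Fano type over the function field of $Z$. Apply Corollary \ref{C1}, and Theorem \ref{T1} with $D=0$. The conclusions spread to a dense open subset of $Z$.
\end{proof}

\end{document}
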